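\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\F}{\mathbf{F}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{A Fekete--Szeg\H{o} theorem for cusp forms on $\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma$ be a finite union of real intervals. We ask whether there are
Maass cusp forms on $\GL(n)$ over $\Q$, with $n$ arbitrarily large, all of
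whose spectral parameters lie near $\Sigma$. At each prime the forms are to be
unramified or of a given cuspidal type. We give a sufficient condition and a
necessary condition. Both are inequalities for an energy of $\Sigma$, and they
differ only in the line on which $\Gamma'/\Gamma$ is evaluated. For forms of
level one, the critical length of an interval lies between $23$ and $30$.
\end{abstract}

\maketitle

\section{Introduction and Main Theorem}

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL(n,\A)$, where
$\A$ is the adele ring of $\Q$, and suppose that $\pi_\infty$ has a vector fixed
by $O(n)$. Then $\pi$ has $n$ spectral parameters $t_1,\dots,t_n\in\C$, which
are conjecturally real. We study the following problem: how large must a compact
set $\Sigma\subset\R$ be in order to accommodate all the parameters of
representations $\pi$ of unbounded degree $n$ and given ramification?

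In terms of $L$-functions, the parameters are defined by
$$L(s,\pi_\infty)=\prod_{j=1}^n\Gamma_\R(s+it_j),\qquad
\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2),$$
so we are asking which gamma factors occur in large degree. The problem has two
classical models. For conjugate sets of algebraic integers near a compact set,
the threshold between finiteness and infinitude is given by logarithmic capacity
(Fekete and Szeg\H{o}~\cite{FS}). For number fields of bounded root
discriminant, finiteness below a threshold comes from the positivity method of
Stark and Odlyzko~\cite{Odlyzko}, and infinitude above a considerably larger one
comes from class field towers~\cite{GS}.

For cusp forms the finiteness side is well developed. Miller~\cite{Miller}
applied the positivity method to $L(s,\pi\times\tilde\pi)$. Chenevier~\cite{Chenevier}
used it to show that only finitely many algebraic $\pi$, of all degrees together,
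have a given conductor and weights in $\{0,\dots,23\}$. On the other side, the
Weyl laws of M\"uller~\cite{Muller} and Lindenstrauss--Venkatesh~\cite{LV} fix
$n$ and let the parameters grow. The symmetric powers of Newton and
Thorne~\cite{NT} give forms of level one in every degree, but their archimedean
parameters grow linearly with $n$. We know of no published result showing that
the positivity method comes near the truth. Our Theorem~\ref{main} shows that it
does: it supplies an existence criterion of the same shape as the finiteness
criterion.

The statement requires some notation for the ramification of $\pi$ and for the
size of $\Sigma$.

\subsection{Types}
Let $q\geq1$ be squarefree and let $n\geq2$. A \emph{type of level $q$ and degree
$n$} is a collection $\tau=(\tau_p)_{p\mid q}$ of irreducible cuspidal
representations of the groups $\GL(n,\F_p)$ such that $-1$ acts trivially on
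$\bigotimes_p\tau_p$. When $q=1$ there is one type in each degree.

We say that $\pi$ has type $\tau$ if $\pi_v$ is spherical for $v\nmid q$,
including $v=\infty$, and $\pi_p|_{\GL(n,\Z_p)}$ contains $\tau_p$ for $p\mid q$.
The last condition holds exactly for the unramified twists of one supercuspidal
representation of depth zero~\cite{MP}. This way of fixing the ramification at
all primes at once is that of~\cite{Weinstein} for $\GL(2)$. As there, the
condition on the global unit $-1$ is necessary.

Let $S(\tau,\Sigma,\varepsilon)$ be the set of unitary cuspidal $\pi$ of type
$\tau$ such that $\dist(t_j,\Sigma)\leq\varepsilon$ in $\C$ for every $j$. We do
not normalize the central character.

\subsection{Energies}
For $\sigma>0$ and $u\in\R$ put
$$k_\sigma(u)=2\re\frac{\Gamma_\R'}{\Gamma_\R}(\sigma+iu),\qquad
P_\sigma(u)=\frac{\sigma}{\pi(\sigma^2+u^2)}.$$
We have $k_\sigma(u)=\log(|u|/2\pi)+o(1)$ as $|u|\to\infty$, and
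\begin{equation}\label{kernels}
k_\sigma=k_{\sigma+2}-2\pi P_\sigma,\qquad k_{\sigma}*P_{\sigma'}=k_{\sigma+\sigma'}.
\end{equation}
The first identity comes from $\Gamma_\R(s+2)=\frac{s}{2\pi}\Gamma_\R(s)$ and the
second is Poisson's formula. In particular $k_\sigma$ tends to
$k_2-2\pi\delta_0$ as $\sigma\to0$. We define the energies of $\Sigma$ on the lines
$\sigma=1$ and $\sigma=0$ by
\begin{align*}
E_1(\Sigma)&=\sup_\mu\iint k_1(t-s)\,d\mu(t)\,d\mu(s),\\
E_0(\Sigma)&=\sup_\rho\left(\iint k_2(t-s)\rho(t)\rho(s)\,dt\,ds-2\pi\int\rho(t)^2dt\right).
\end{align*}
Here $\mu$ runs over probability measures on $\Sigma$ and $\rho$ over probability
densities in $L^2(\Sigma)$.

\subsection{Main Theorem}

\begin{Theorem}\label{main}
Let $q$ be squarefree and let $\Sigma\subset\R$ be a finite union of compact
intervals of positive length.
\begin{enumerate}
\item Suppose $E_0(\Sigma)+\log q>0$, and let $\varepsilon>0$. If $q>1$, then
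$S(\tau,\Sigma,\varepsilon)\neq\emptyset$ for all but finitely many types $\tau$
of level $q$, of all degrees together. If $q=1$, then
$S(\tau,\Sigma,\varepsilon)\neq\emptyset$ in infinitely many degrees.
\item Suppose $E_1(\Sigma)+\log q<0$. Then for some $\varepsilon>0$ we have
$S(\tau,\Sigma,\varepsilon)=\emptyset$ for all but finitely many types $\tau$ of
level $q$.
\end{enumerate}
\end{Theorem}

Part (2) is the classical positivity argument; note that $k_1(0)=-\log(4\pi e^\gamma)$
involves Odlyzko's constant. Part (1) is the new result. Estimating the two
energies of an interval, we will obtain the following.

\begin{Cor}\label{cor}
For every $\varepsilon>0$ there are everywhere spherical cuspidal representations
of $\GL(n,\A)$, with $n$ arbitrarily large, whose parameters all lie within
$\varepsilon$ of $[-15,15]$. The same statement is false for $[-23/2,23/2]$.
\end{Cor}

Thus Hermite--Minkowski finiteness fails for Maass forms already in conductor
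one, and the length at which it fails is known to within a factor $30/23$. We do
not determine the exact threshold. The forms we construct are not claimed to be
algebraic.

The proof of part (1) uses a Poincar\'e series for which only the identity term
survives unfolding. The main work, in Section~\ref{local}, is to find an
archimedean test function which has the support needed for this and whose
spectrum is confined to $\Sigma$. The global argument then divides into two
cases. If $q>1$ the type forces cuspidality. If $q=1$ we exclude Eisenstein
series by means of Hecke operators.

\section{Whittaker functions for $\GL(n,\R)$}\label{local}

\subsection{The Whittaker transform}
Let $U\subset G=\GL(n)$ be the upper unipotent subgroup, let $\delta$ be the
modulus character of the upper triangular subgroup, and let
$\psi(u)=\exp(2\pi i\sum_au_{a,a+1})$ on $U(\R)$. To a function $h$ on $\R^n$ we
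attach the function
$$W_h(ue^xk)=\psi(u)\delta^{1/2}(e^x)h(x),\qquad e^x=\diag(e^{x_1},\dots,e^{x_n}),\quad k\in O(n).$$
Its norm on $U(\R)\backslash G(\R)$ is $\|h\|=\|h\|_{L^2(\R^n)}$. Let $\Psi_t$ be the
function for which $W_{\Psi_t}$ is the spherical Whittaker function with parameter
$t$. It is normalized so that, for real distinct $t_a$, it is asymptotic to the
sum over all orderings of $t$ of
$e^{i\langle t,x\rangle}\prod_{a<b}\Gamma_\R(i(t_b-t_a))$ as all
$x_a-x_{a+1}\to-\infty$. Write $e_a$ for the standard basis vectors, and put
$$D_a=-i\,\partial/\partial x_a,\qquad b_a=2\pi e^{x_a-x_{a+1}}.$$

We need four facts about these functions, which are the eigenfunctions of the
open quantum Toda chain. The references state them after an affine change of the
variables $x$ and a rescaling of $t$.

\begin{enumerate}
\item[(W1)] $\Psi_t(x)$ is entire and symmetric in $t$, and
$$\Psi_t(x_1,\dots,x_n)=\Psi_{-t}(-x_n,\dots,-x_1),\qquad
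|\Psi_t(x)|\leq\Psi_{i\im t}(x).$$
The last two properties follow from Givental's integral formula~\cite{GKLO}.
\item[(W2)] Put $A_0=1$, $A_1=z-D_1$ and $A_a=(z-D_a)A_{a-1}-b_{a-1}^2A_{a-2}$.
The coefficients of the polynomial $A_n(z)$ are commuting, formally self-adjoint
operators, and $A_n(z)\Psi_t=\prod_j(z-t_j)\Psi_t$; see~\cite{KL}. In particular
$H=\sum D_a^2+2\sum b_a^2$ has eigenvalue $\sum t_j^2$.
\item[(W3)] For a suitable constant $C_n>0$ put
$$m(t)=C_n\prod_{a<b}(t_a-t_b)\sinh\tfrac\pi2(t_a-t_b).$$
Then $h\mapsto\hat h(t)=\int h\overline{\Psi_t}\,dx$ extends to a unitary map from
$L^2(\R^n)$ onto the symmetric functions in $L^2(\R^n,m\,dt)$;
see~\cite[Ch.~15]{Wallach} and~\cite{Kozlowski}.
\item[(W4)] We have the Pieri formula (\cite{Babelon},~\cite{vDE})
$$e^{2x_n}\Psi_t(x)=\sum_{a=1}^n\beta_a(t)\Psi_{t-2ie_a}(x),\qquad
\beta_a(t)=\prod_{b\neq a}\frac{2\pi}{i(t_a-t_b)}.$$
\end{enumerate}

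For $h\neq0$ let $\nu_h$ be the probability measure $|\hat h|^2m\,dt/\|h\|^2$ on
$\R^n$. Throughout this section we put $\lambda=\log q$ and assume
$$\kappa:=E_0(\Sigma)+\lambda>0.$$
We set $c=\kappa/24$. Implied constants may depend on $\Sigma$, $q$ and
$\varepsilon$. The goal of the section is the following.

\begin{Prop}\label{test}
Let $\varepsilon>0$. For all large $n$ there is a nonzero $h\in C_c^\infty(\R^n)$
such that
\begin{enumerate}
\item $|x_a-(\lambda-c)a|\leq2\sqrt n$ for all $a$ on the support of $h$, and
\item $\nu_h\{t:\dist(t_j,\Sigma)\geq\varepsilon\text{ for some }j\}=O_A(n^{-A})$
for every $A>0$.
\end{enumerate}
\end{Prop}

We first construct a function of about $n^{1/4}$ variables with the right
spectrum, controlling only its first and last coordinates. We then place many
such functions side by side.

\subsection{Bounds for the extreme coordinates}
Say that a function has \emph{Gaussian decay} if it is $O(e^{-\eta|\re t|^2})$ for
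some $\eta>0$.

\begin{lemma}\label{ends}
Let $\Phi$ be antisymmetric, holomorphic and of Gaussian decay on
$\{t\in\C^N:|\im t_a|<3/2\}$. There is an $h\in L^2(\R^N)$ with
$|\hat h|^2m=|\Phi|^2$ on $\R^N$, such that both $\|e^{x_N}h\|^2$ and
$\|e^{-x_1}h\|^2$ are at most
$$N\max_\pm\int_{\R^N}|\Phi(t\pm ie_1)|^2\prod_{b>1}\frac{2\pi}{|t_1-t_b+i|}\,dt.$$
\end{lemma}

\begin{proof}
Suppose first that $F$ is symmetric and entire, with Gaussian decay on every
horizontal strip, and let $h=\int F\Psi_t\,m\,dt$, so that $\hat h=F$. The
functions $\beta_am$ are entire. By (W4) and a shift of contour, which (W1)
justifies, $e^{2x_N}h$ is the function with transform
$$F_1(t)=\frac1{m(t)}\sum_a(F\beta_am)(t+2ie_a)=(-1)^{N-1}\sum_a\beta_a(t)F(t+2ie_a).$$
The poles in this sum cancel by the symmetry of $F$. Hence $F_1$ is entire with
Gaussian decay, and lies in $L^2(m)$. Therefore
$$\|e^{x_N}h\|^2=N\int(F\beta_1m)(t+2ie_1)\,\overline{F(\bar t)}\,dt.$$
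Replacing $t_1$ by $t_1-i$ gives
\begin{equation}\label{moment}
\|e^{x_N}h\|^2=N\int|F(t+ie_1)|^2\,m_1(t)\,dt,
\end{equation}
where
$$m_1(t)=(\beta_1m)(t+ie_1)=m(t)\prod_{b>1}
\frac{2\pi\cosh\frac\pi2(t_1-t_b)}{(t_1-t_b)\sinh\frac\pi2(t_1-t_b)}.$$

The function $f(u)=(u/\sinh\frac{\pi u}2)^{1/2}$ is even and holomorphic for
$|\im u|<2$. We now take
$$F(t)=C_N^{-1/2}\,\Phi(t)\prod_{a<b}\frac{f(t_a-t_b)}{t_a-t_b}.$$
This is symmetric and satisfies $|F|^2m=|\Phi|^2$. For real $t_2,\dots,t_N$ it is
holomorphic in $|\im t_1|\leq1$, with Gaussian decay in all variables. Let
$\hat h=F$. Apply Eq.~(\ref{moment}) to the convolution of $F$ with a Gaussian
whose variance tends to $0$. Dominated convergence on the right and Fatou's lemma
on the left show that (\ref{moment}) holds for $F$ with $\leq$ in place of equality.
Since $|f(u+i)|^2=|u+i|/\cosh\frac{\pi u}2$, this is the required bound. The bound
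for $e^{-x_1}h$ follows from the symmetry in (W1).
\end{proof}

\begin{lemma}\label{equilibrium}
There is a probability density $\rho$, continuous on $\Sigma$ and zero elsewhere,
such that for all $t\in\R$
$$(k_2*\rho)(t)-2\pi\rho(t)\geq E_0(\Sigma),\qquad
V(t):=\int\log\frac{|t-s+i|}{2\pi}\rho(s)\,ds\geq E_0(\Sigma).$$
\end{lemma}

\begin{proof}
The first term of the functional defining $E_0=E_0(\Sigma)$ is bounded, so a
maximizing sequence is bounded in $L^2(\Sigma)$. The functional is weakly upper
semicontinuous on bounded sets, and hence has a maximizer $\rho$. Put $v=k_2*\rho$
and $w=v-2\pi\rho$. The variational conditions say that $w\leq E_0$ almost
everywhere on $\Sigma$, with equality where $\rho>0$. So we may take
$2\pi\rho=\max(v-E_0,0)$ on $\Sigma$, and then $w\geq\min(v,E_0)$ on $\R$.

By Eq.~(\ref{kernels}) we have $w*P_\sigma=k_\sigma*\rho$. In particular
$v=w*P_2$. As $v$ and $w$ tend to $+\infty$ at infinity, it follows that
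$$\min v>\inf w\geq\min(\min v,E_0).$$
Hence $v>E_0$ and $w\geq E_0$ everywhere. Finally
$\int_1^3k_\sigma(u)\,d\sigma=2\log(|u+i|/2\pi)$, so that
$V=\frac12\int_1^3w*P_\sigma\,d\sigma\geq E_0$.
\end{proof}

Let $\gamma_N$ be the centered Gaussian density on $\R$ with variance $N^{-2/3}$.

\begin{lemma}\label{block}
For all large $N$ there is an $h_N\in L^2(\R^N)$ of norm $1$ such that
\begin{equation}\label{blockends}
\|e^{x_N}h_N\|^2,\ \|e^{-x_1}h_N\|^2\leq e^{(\lambda-6c)N},
\end{equation}
and such that for every measurable $g\geq0$ on $\R$
\begin{equation}\label{intensity}
\int\sum_jg(t_j)\,d\nu_{h_N}\ll N\int g(t)\,(1_\Sigma*\gamma_N)(t)\,dt.
\end{equation}
\end{lemma}

\begin{proof}
We apply Lemma~\ref{ends} to a determinant of functions of one variable. These
are built from the two-body scattering phase of the Toda chain,
$$\vartheta(z)=\frac1{2i}\log\frac{\Gamma_\R(2+iz)}{\Gamma_\R(2-iz)},\qquad|\im z|<2,\quad\vartheta(0)=0.$$
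(The same phase, and an integral equation of the shape
$k_2*\rho-2\pi\rho=\text{const}$, occur in Sutherland's Bethe ansatz for the Toda
lattice~\cite{Sutherland}.) For real $u$ we have $2\vartheta'(u)=k_2(u)$ and
$2\im\vartheta(u\pm i)=\pm\log(|u+i|/2\pi)$. Put
$$\Theta(z)=\int\vartheta(z-s)\rho(s)\,ds+\left(\frac\lambda2-\frac\kappa4\right)z.$$
Then $\Theta$ is real on $\R$, and Lemma~\ref{equilibrium} gives, for real $t$,
\begin{equation}\label{Theta}
\Theta'(t)\geq\pi\rho(t)+\frac\kappa4,\qquad
2|\im\Theta(t\pm i)|=V(t)+\lambda-\frac\kappa2.
\end{equation}

Divide $\Sigma$ into finitely many intervals $I$ of length at most $\eta$. Let $I^0$
be the concentric interval of length $(1-\eta)|I|$. Let $L_I$ be the length of
$\Theta(I^0)$, and put $B_I=\max_I\Theta'/L_I$. By Eq.~(\ref{Theta}) and the
continuity of $\Theta'$, we may fix $\eta$ so small that for all $I$
\begin{equation}\label{eta}
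L_I>\pi\int_I\rho,\qquad B_I|I|e^{\eta/2}\leq e^{\kappa/10}.
\end{equation}
Choose integers $N_I=N\int_I\rho+O(1)$ with sum $N$. For large $N$, the first
inequality lets us choose $N_I$ distinct numbers $\omega\in(2\pi/L_I)\Z$ with
$|\omega|\leq N$. For each $I$ and each such $\omega$ form the function
$$B_I^{1/2}\chi_I(z)e^{i\omega\Theta(z)},\qquad\chi_I=1_I*\gamma_N.$$
Call these functions $\varphi_1,\dots,\varphi_N$, and put
$\Phi=\det(\varphi_a(t_b))/\sqrt{N!}$. We have
$|\chi_I(t+iy)|\leq\exp(y^2N^{2/3}/2)\chi_I(t)$, and $\im\Theta$ grows at most
logarithmically for $|y|<3/2$. So $\Phi$ satisfies the hypotheses of
Lemma~\ref{ends}.

On the union of the intervals $I^0$, the function $\chi_I$ differs from $1_I$ by
$O(N^{-A})$ for every $A$. The functions $L_I^{-1/2}e^{i\omega\Theta}$ are
orthonormal on $I^0$ for the measure $d\Theta$. Hence the Gram matrix
$\mathcal G$ of the $\varphi_a$ in $L^2(\R)$ satisfies $\mathcal G\geq1-N^{-2}$, and so
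$\|\Phi\|^2=\det\mathcal G\geq1/2$. The one-point intensity of the probability
measure $|\Phi|^2dt/\|\Phi\|^2$ is the diagonal of the kernel of the orthogonal
projection onto the span of the $\varphi_a$. It is therefore at most
$\|\mathcal G^{-1}\|\sum_a|\varphi_a|^2\ll N\,1_\Sigma*\gamma_N$.

It remains to estimate the integral in Lemma~\ref{ends}. Put
$r_t(s)=2\pi/|t-s+i|$. Expand the determinant along the variable $t_1$ and apply
the Cauchy--Schwarz inequality. The integrals over $t_2,\dots,t_N$ are then Gram
determinants for the weight $r_{t_1}$. By Hadamard's inequality, the integral in
question is at most
\begin{equation}\label{hadamard}
\sum_a\int_\R|\varphi_a(t\pm i)|^2\prod_{b\neq a}
\left(\int|\varphi_b(s)|^2r_t(s)\,ds\right)dt.
\end{equation}
The function $\log r_t$ is $\frac12$-Lipschitz. So if $\varphi_b$ belongs to the
interval $I$, then Eq.~(\ref{eta}) gives
$\int|\varphi_b|^2r_t\leq e^{\kappa/8}\min_Ir_t$ for large $N$, uniformly in $t$.
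Since $\log r_t=O(\log(2+|t|))$ on $\Sigma$, the product in (\ref{hadamard}) is at
most
$$(2+|t|)^{O(1)}\exp\left(N\left(\kappa/8-V(t)\right)\right).$$
On the other hand, by Eq.~(\ref{Theta}),
$$|\varphi_a(t\pm i)|^2\ll(1_\Sigma*\gamma_N)(t)\,
\exp\left(N^{2/3}+N\left(V(t)+\lambda-\kappa/2\right)\right).$$
The terms $V(t)$ cancel, and (\ref{hadamard}) is at most
$\exp(N(\lambda-3\kappa/8+o(1)))$. As $6c=\kappa/4$, we may take for $h_N$ the
function given by Lemma~\ref{ends}, divided by its norm.
\end{proof}

\subsection{Proof of Proposition~\ref{test}}
Let $N=\lfloor n^{1/4}\rfloor$. Divide the indices $1,\dots,n$ into blocks
$s_j<a\leq s_{j+1}$ of sizes $N_j\in\{N,N+1\}$. Let $\tilde h$ be the tensor product
over the blocks of the functions $h_{N_j}$, the $j$th factor being translated by
$(\lambda-c)(s_j+N_j/2)$ in each of its coordinates. Such a translation multiplies
the Whittaker transform by a function of modulus $1$.

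Fix a real polynomial $r$ such that, on $\R$, we have $|r|\leq1/2$ within
distance $\varepsilon/2$ of $\Sigma$, and $|r|\geq1$ at distance at least
$\varepsilon$ from $\Sigma$. Put
$$k=\lceil\log^2n\rceil,\qquad Q(t)=\sum_{j=1}^nr(t_j)^{2k},\qquad l_0=\deg Q=O(\log^2n).$$
For property (2) it will suffice to show that $\int Q\,d\nu_h=O_A(n^{-A})$.
A \emph{word} of length $l$ will mean a product of $l$ of the operators $D_a,b_a$.
We call a quantity \emph{moderate} if it is at most $\exp(O(\log^3n))$.

\emph{Derivatives on one block.} Eq.~(\ref{intensity}) gives
$\|H^jh_N\|\leq(CN)^j$ for $j\leq l_0$, and shows that $h_N$ is in the domain of
every power of $H$. The operator $H$ is Nelson's Laplacian for the group
generated by the $D_a$ and $b_a$. Hence $h_N$ is a smooth vector for this
group~\cite{Nelson}. For a smooth vector $v$, let $M_l(v)$ be the maximum of
$\|Yv\|$ over words $Y$ of length at most $l$. If $X$ is a word of length $1$, then
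$[H,X]$ is a combination of words of length $2$ whose coefficients have total
absolute value at most $8$. So for $Y$ of length $l$,
$$\|XYv\|^2\leq\langle HYv,Yv\rangle\leq\left(M_l(Hv)+8lM_{l+1}(v)\right)M_l(v).$$
It follows that $M_{l+1}(v)\leq(8l+1)M_l(v)+M_l(Hv)$, and by induction
\begin{equation}\label{words}
M_l(h_N)\leq\exp(O(l\log N)),\qquad0\leq l\leq l_0.
\end{equation}
The same holds for $h_{N+1}$.

\emph{Truncation.} For each block consider the inequalities
\begin{gather*}
x_{s_j+1}\geq(\lambda-c)s_j+cN_j/2,\qquad x_{s_{j+1}}\leq(\lambda-c)s_{j+1}-cN_j/2,\\
x_a-x_{a+1}\leq N\qquad(s_j<a<s_{j+1}).
\end{gather*}
Write each of them as $\ell_i(x)\geq0$, where $\ell_i$ is the difference of the two
sides. Let $\theta\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to
$1$ on $[1,\infty)$, with $|\theta^{(l)}|\leq C^l(l!)^2$. We put
$$h=\tilde h\prod_i\theta(\ell_i).$$
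The inequalities imply $|x_a-(\lambda-c)a|\leq N^2+O(N)$, which gives property (1).

By Chebyshev's inequality, each set $\{\ell_i<1\}$ has measure $O(e^{-c'N})$ with
respect to $|\tilde h|^2dx$, for a constant $c'>0$. For the first two inequalities
this follows from Eq.~(\ref{blockends}), which gives the bound $e^{2-4cN}$. For the
others it follows from $\|b_ah_{N_j}\|^2\ll N$. Hence $\|h-\tilde h\|$ is
exponentially small in $N$.

\emph{Comparison with the separate blocks.} Call $b_a$ \emph{weak} if $a$ and $a+1$
lie in different blocks. On the support of $h$, a weak $b_a$ is at most
$2\pi e^{-cN}$. Let $Y$ be a word of length at most $l_0$. Move its factors $b_a$ to
the left, and apply Leibniz's rule and Eq.~(\ref{words}). Each variable occurs in
only two of the $\ell_i$. We find that $\|Yh\|$ is moderate, and that
$e^{cN}\|Yh\|$ is moderate if $Y$ contains a weak letter.

Write $Q$ as a polynomial in the elementary symmetric functions, and substitute
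the coefficients of $A_n(z)$. By (W2) we obtain a formally self-adjoint operator
$\mathcal Q$ with
$$\langle\mathcal Qh,h\rangle=\|h\|^2\int Q\,d\nu_h.$$
The $l$th coefficient of $A_n(z)$ is a signed sum of at most $(2n)^l$ words of
length $l$. So by Newton's identities $\mathcal Q$ is a combination of words of
length at most $l_0$, whose coefficients have moderate total absolute value.

Let $\mathcal Q_0$ be obtained by deleting the words which contain a weak letter.
When the weak $b_a$ are set equal to zero, $A_n(z)$ becomes the product of the
corresponding polynomials for the blocks. Therefore $\mathcal Q_0$ is the sum over
the blocks of the operators with eigenvalue $\sum r(t_j)^{2k}$. By
Eq.~(\ref{intensity}),
$$\langle\mathcal Q_0\tilde h,\tilde h\rangle\ll
n\int r^{2k}\,(1_\Sigma*\gamma_N+1_\Sigma*\gamma_{N+1})\ll n4^{-k}.$$
Finally
$$\langle\mathcal Qh,h\rangle-\langle\mathcal Q_0\tilde h,\tilde h\rangle
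=\langle(\mathcal Q-\mathcal Q_0)h,h\rangle+\langle\mathcal Q_0h,h-\tilde h\rangle
+\langle h-\tilde h,\mathcal Q_0\tilde h\rangle.$$
Each term on the right is bounded by a moderate quantity times one which is
exponentially small in $N$. Thus $\int Q\,d\nu_h\ll n4^{-k}$, and the proposition
follows. \qed

\section{Proof of Theorem~\ref{main}(1) in the case of $q>1$}

\subsection{Poincar\'e series}
Globalization by means of Poincar\'e series goes back to Henniart and Vign\'eras;
see~\cite[\S5]{Shahidi}. The idea of removing the other Weyl elements by a
condition on supports is used in the level aspect by Blomer~\cite{Blomer}. In this
subsection and the next we allow $q=1$.

Extend $\psi$ to the standard character of $U(\Q)\backslash U(\A)$, and give this
quotient volume $1$. If $g\in G(\A)$ has Iwasawa decomposition
$u\diag(y_1,\dots,y_n)k$, put $\hgt_a(g)=\log|y_a|_\A$.

We call a locally constant function $W_f$ on $G(\A_f)$ \emph{admissible} if the
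following hold.
\begin{enumerate}
\item It transforms on the left by $\psi$ under $U(\A_f)$, has compact support
modulo $U(\A_f)$, and has norm $1$.
\item On its support, $|\hgt_a+\lambda a|\leq\sqrt n$ for all $a$.
\item $W_f(-g)=W_f(g)$, and $W_f(zg)W_f(g)=0$ for all rational scalars $z\neq\pm1$.
\end{enumerate}
For $h\in C_c^\infty(\R^n)$ put $W=W_h\otimes W_f$ and
$$\mathcal P(h,W_f)(g)=\sum_{\gamma\in U(\Q)\backslash G(\Q)}W(\gamma g).$$
This is a continuous function of compact support on $G(\Q)\backslash G(\A)$.

\begin{lemma}\label{unfold}
Let $n$ be large and let $W_f$ be admissible. Suppose that
$|x_a-(\lambda-c)a|\leq n^{9/10}$ for all $a$ on the support of $h$. Then
$\|\mathcal P(h,W_f)\|^2=2\|h\|^2$.
\end{lemma}

\begin{proof}
Unfolding and the Bruhat decomposition give
$$\|\mathcal P(h,W_f)\|^2=\sum_\gamma\int_{U(\A)\backslash G(\A)}
\int_{U_\gamma(\Q)\backslash U(\A)}W(\gamma ug)\,\overline{\psi(u)W(g)}\,du\,dg,$$
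where $\gamma$ runs over the rational monomial matrices and
$U_\gamma=U\cap\gamma^{-1}U\gamma$. A term vanishes unless
$\psi(\gamma u\gamma^{-1})=\psi(u)$ on $U_\gamma(\A)$. Let $w(a)$ be the column of the
nonzero entry in row $a$ of $\gamma$. Testing on the root subgroup in position
$(w(a),w(a+1))$, we find that $w(a+1)\leq w(a)+1$ for all $a$.

If $w(1)=1$, then $w$ is the identity, and the condition on $\psi$ makes $\gamma$
a scalar. By admissibility the scalars contribute $2\|h\|^2$.

If $w(1)>1$, then $w(n)<w(1)$. For otherwise $w$, in rising from the value $1$ to
$w(n)$, would take the value $w(1)$ a second time. Now $e^{\hgt_n(\gamma g)}$ is the
adelic norm of the last row of $\gamma g$, and this row is a rational multiple of
row $w(n)$ of $g$. Hence $\hgt_n(\gamma g)\geq\hgt_{w(n)}(g)$. The first column of
$(\gamma g)^{-1}$ gives in the same way $\hgt_1(\gamma g)\leq\hgt_{w(1)}(g)$. Thus
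$$\hgt_1(\gamma g)-\hgt_n(\gamma g)\leq\hgt_{w(1)}(g)-\hgt_{w(n)}(g).$$
On the support of $W$ we have $|\hgt_a+ca|\leq2n^{9/10}$. If both $g$ and $\gamma g$
lay in this support, we would get $c(n-1)\leq8n^{9/10}$, which is false for large
$n$. So these terms vanish.
\end{proof}

\subsection{Location of the spectrum}
By Langlands' decomposition~\cite{Langlands}, $L^2(G(\Q)\backslash G(\A))$ is a
direct integral of representations $\Pi$ unitarily induced from products
$\pi_1\otimes\dots\otimes\pi_r$ of discrete automorphic representations. By M\oe glin
and Waldspurger~\cite{MW}, a discrete representation which is not cuspidal is a
quotient of the representation induced from
$\sigma|\det|^{(d-1)/2}\otimes\dots\otimes\sigma|\det|^{(1-d)/2}$, with $\sigma$ cuspidal and
$d\geq2$.

A nonzero vector $f$ defines a probability measure $\nu_f$ on the set of these
$\Pi$. If $f$ is fixed by $O(n)$, then almost every $\Pi$ has parameters
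$t(\Pi)\in\C^n/S_n$, namely those of the $\pi_i$ taken together. Let
$\mathcal S(\varepsilon)$ be the set of $\Pi$ whose parameters all lie within
$\varepsilon$ of $\Sigma$.

\begin{Prop}\label{global}
Let $h$ be as in Proposition~\ref{test} and let $f=\mathcal P(h,W_f)$. Then $f\neq0$
for large $n$, and $\nu_f(\mathcal S(3\varepsilon))\to1$ as $n\to\infty$, uniformly in
the admissible function $W_f$.
\end{Prop}

\begin{proof}
Let $M(t)$ be symmetric, and suppose that it is the Fourier transform of a finite
measure supported in the Euclidean ball of radius $n^{5/6}$. We claim that
\begin{equation}\label{multiplier}
\int|M(t(\Pi))|^2\,d\nu_f\leq\int_{\R^n}|M|^2\,d\nu_h.
\end{equation}
Suppose first that the measure is a smooth function, and allow the radius
$n^{5/6}+1$. By the spherical Paley--Wiener theorem~\cite[Ch.~IV, \S7]{Helgason},
$M$ is the spherical transform of a smooth bi-$O(n)$-invariant function supported
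in the ball of the same radius. Right convolution with this function takes $W_h$
to $W_{h'}$, where $\hat h'=M\hat h$, and it takes $f$ to $\mathcal P(h',W_f)$. The
Iwasawa projection does not increase distances, so the support of $h'$ lies within
$n^{5/6}+1$ of that of $h$. Lemma~\ref{unfold} applies to both $h$ and $h'$, and
gives equality in (\ref{multiplier}). The general case follows by mollifying the
measure and using Fatou's lemma.

We first bound the imaginary parts of the parameters. For $X=\pm n^{1/3}$ and
$|\omega|=1$ take
$$M_\omega(t)=\prod_{j=1}^n\left(1+\omega n^{-2}e^{iXt_j}\right).$$
Then $|M_\omega|\leq2$ on $\R^n$. By Jensen's formula, the mean of $|M_\omega(t)|^2$
over $\omega$ is at least $\prod_j\max(1,n^{-2}|e^{iXt_j}|)^2$. This is at least $n^2$
if $|e^{iXt_j}|\geq n^3$ for some $j$. So Eq.~(\ref{multiplier}) shows that, outside a
set of $\nu_f$-measure at most $8/n^2$,
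\begin{equation}\label{tempered}
|\im t_j|\leq3n^{-1/3}\log n\qquad\text{for all }j.
\end{equation}

We turn to the real parts. Fix a function $\phi\colon\R\to[1/4,3]$ which is the Fourier
transform of a compactly supported measure, with $\phi\leq1/2$ within distance
$\varepsilon$ of $\Sigma$ and $\phi\geq2$ at distance at least $2\varepsilon$. Such a
function is obtained by convolving a suitable continuous function with a Fej\'er
kernel. Take
$$M(t)=\sum_j\phi(t_j)^l,\qquad l=\lceil3\log_2n\rceil.$$
By Proposition~\ref{test}(2), the right side of (\ref{multiplier}) is at most
$n^24^{-l}+O_A(n^{2-A}9^l)$, which tends to $0$. The derivative of $\phi$ is bounded
on $|\im t|\leq1$. So when (\ref{tempered}) holds we have
$\phi(t_j)^l=\phi(\re t_j)^l(1+o(1))$, uniformly. All the terms of $M(t)$ then have
positive real part, and $\re M(t)\geq1$ as soon as
$\dist(\re t_j,\Sigma)\geq2\varepsilon$ for some $j$. By Eq.~(\ref{multiplier}) the
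set where this happens has $\nu_f$-measure tending to $0$.
\end{proof}

\subsection{Imposing the type}
Now let $q>1$, and let $\tau$ be a type of level $q$ and degree $n$. Write
$K_p=\GL(n,\Z_p)$. For $p\nmid q$, let $W_p^0$ be the function supported on
$U(\Q_p)K_p$ with $W_p^0(uk)=\psi(u)$.

For $p\mid q$ put $d_p=\diag(p,p^2,\dots,p^n)$. The character
$u\mapsto\psi(d_pud_p^{-1})$ of $U(\Z_p)$ is inflated from a nondegenerate character
of $U(\F_p)$. Being cuspidal, $\tau_p$ has a Whittaker model for this character; let
$J$ be a nonzero function in it. Define $W_p$, with support in $U(\Q_p)d_pK_p$, by
$$W_p(ud_pk)=\psi(u)J(k\bmod p).$$
Under right translation by $K_p$ it generates $\tau_p$.

Let $W_f$ be the product of these local functions, scaled to have norm $1$. On its
support $\hgt_a=-a\log q$, and the first diagonal entry in the Iwasawa
decomposition has fixed valuation at every prime. Moreover $W_f$ is even, by the
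definition of a type. So $W_f$ is admissible.

The vector $f=\mathcal P(h,W_f)$ is spherical away from $q$ and generates $\tau_p$ for
$p\mid q$. Hence for $\nu_f$-almost every $\Pi$ and each $p\mid q$, the
representation $\Pi_p$ contains $\tau_p$, and so has a supercuspidal constituent. A
representation induced from a proper parabolic subgroup has no such constituent.
Therefore almost every $\Pi$ is cuspidal of type $\tau$. By
Proposition~\ref{global}, $S(\tau,\Sigma,3\varepsilon)$ is nonempty once $n$ exceeds a
bound independent of $\tau$. There are finitely many types in each degree, and
$\varepsilon$ is arbitrary. This proves Theorem~\ref{main}(1) for $q>1$.

\section{Proof in the case of $q=1$}

We may assume $3\varepsilon<1/2$. Suppose that the everywhere spherical cuspidal
representations with parameters within $3\varepsilon$ of $\Sigma$ have bounded
degree; here we include degree $1$. By the discreteness of the cuspidal spectrum,
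each of them is then of the form $\sigma_i|\det|^{is}$ with $1\leq i\leq r$ and
$|s|\leq C$, for a fixed finite list $\sigma_1,\dots,\sigma_r$ and a constant $C$. We
will derive a contradiction.

Let $T_p$ be $p^{-(n-1)/2}$ times the Hecke operator of $K_p\diag(p,1,\dots,1)K_p$.
Its eigenvalue $a_\Pi(p)$ on an unramified $\Pi$ is the sum of the Satake parameters
at $p$. Let $\Pi\in\mathcal S(3\varepsilon)$ be everywhere spherical. No two of its
parameters differ by $i$, so all the representations from which it is induced are
cuspidal. Thus $a_\Pi(p)$ is a sum of at most $n$ terms $a_{\sigma_i}(p)p^{is}$ with
$|s|\leq C$, the pairs $(i,s)$ being independent of $p$.

Put $L=\lfloor\sqrt n\rfloor$. For large $n$ there are more than $rL$ primes in
$(n,2n]$. We may therefore choose a unit vector $(c_p)$, indexed by these primes,
such that
$$\sum_pc_p\,a_{\sigma_i}(p)\left(\log\frac pn\right)^l=0\qquad(1\leq i\leq r,\quad0\leq l<L).$$
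Expand $(p/n)^{is}$ by Taylor's formula, and use the trivial bound
$a_{\sigma_i}(p)\ll p^{O(1)}$. We find that
\begin{equation}\label{small}
\left|\sum_pc_pa_\Pi(p)\right|\leq n^{O(1)}\frac{C^L}{L!}=o(1),
\end{equation}
uniformly for everywhere spherical $\Pi\in\mathcal S(3\varepsilon)$.

Let $T=\sum_pc_pT_p$ and $W^0=\bigotimes_pW_p^0$. The function $W^0$ is admissible,
and we claim that $TW^0$ is also. A right $K_p$-invariant Whittaker function
vanishes at non-dominant diagonal matrices. So $T_pW_p^0$ is supported on the single
double coset $U(\Q_p)\diag(1,\dots,1,p^{-1})K_p$. Exactly one of the cosets making
up $T_p$ contributes there, and so $|T_pW_p^0|=p^{-(n-1)/2}$ on this double coset.
Its volume modulo $U(\Q_p)$ is $p^{n-1}$. Hence the functions $T_pW^0$ are
orthonormal and $\|TW^0\|=1$. On the support of $TW^0$ we have
$|\hgt_a|\leq\log2n$, and the first diagonal entry is a unit at every prime. This
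proves the claim.

Put $f_0=\mathcal P(h,W^0)$ and $f=\mathcal P(h,TW^0)=Tf_0$. These vectors have the same
norm by Lemma~\ref{unfold}. Therefore
$$\nu_f(\mathcal S(3\varepsilon))=\int_{\mathcal S(3\varepsilon)}
\left|\sum_pc_pa_\Pi(p)\right|^2d\nu_{f_0}.$$
The right side tends to $0$ by Eq.~(\ref{small}), while the left side tends to $1$ by
Proposition~\ref{global}. This contradiction completes the proof of
Theorem~\ref{main}(1).

\section{Finiteness, and the energies of an interval}

\subsection{Proof of Theorem~\ref{main}(2)}
We follow Stark's form of the positivity argument; compare~\cite{Odlyzko},
\cite{Miller} and~\cite{Chenevier}. Let $\pi$ be unitary cuspidal, of a type of level
$q$. Its local Langlands parameters are tame with trivial monodromy, so the
conductor $\mathfrak q$ of $\pi\times\tilde\pi$ is at most $q^{n^2}$. Put
$$\Lambda(s)=\mathfrak q^{s/2}\prod_{j,l}\Gamma_\R(s+it_j-it_l)\cdot L(s,\pi\times\tilde\pi).$$
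The function $s(s-1)\Lambda(s)$ is entire of order one, is invariant under
$s\mapsto1-s$, and has no zeros with $\re s>1$. The Dirichlet series of $-L'/L$ has
nonnegative coefficients (see~\cite[Ch.~5]{IK}). For $\sigma>1$, Hadamard's
factorization gives $\re\Lambda'/\Lambda(\sigma)+1/\sigma+1/(\sigma-1)\geq0$. Hence
$$n^2\log q+\sum_{j,l}2\re\frac{\Gamma_\R'}{\Gamma_\R}(\sigma+it_j-it_l)
\geq-\frac2\sigma-\frac2{\sigma-1}.$$

Choose $\eta>0$ with $E_1(\Sigma)+\log q+\eta<0$. By continuity we may fix
$\sigma>1$ and $\varepsilon>0$ so that each summand is at most $k_1(s_j-s_l)+\eta$
whenever $s_j,s_l\in\Sigma$ lie within $\varepsilon$ of $t_j,t_l$. For
$\pi\in S(\tau,\Sigma,\varepsilon)$ the left side is then at most
$n^2(E_1(\Sigma)+\log q+\eta)$. This bounds $n$. \qed

\subsection{Proof of Corollary~\ref{cor}}
We must show that $E_0([-15,15])>0$ and $E_1([-23/2,23/2])<0$. We use Gauss's
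integral for $\Gamma'/\Gamma$ in the form
\begin{equation}\label{gauss}
k_\sigma(u)=\log\frac{|u|}{2\pi}+\int_0^\infty
\left(\frac1x-\frac{2e^{-\sigma x}}{1-e^{-2x}}\right)\cos ux\,dx.
\end{equation}

\emph{The interval of length $30$.} Take $\rho(t)=(1+2y^2)/50$, where $y=t/15$, and
let $\hat\rho$ be its Fourier transform. By Eq.~(\ref{gauss}) and Parseval's
identity, $E_0$ is at least
\begin{multline*}
\iint\log\frac{|t-s|}{2\pi}\rho(t)\rho(s)\,dt\,ds-\pi\int\rho^2\\
-\int_0^\infty\left(\coth x-\frac1x\right)|\hat\rho(x)|^2\,dx.
\end{multline*}
The double integral equals $\log(15/\pi)-\frac32+\frac2{25}>0.1433$. The second term
is $47\pi/1250<0.1182$. With $z=15x$ we have
$$z\hat\rho(x)=\left(\frac95-\frac{12}{5z^2}\right)\sin z+\frac{12}{5z}\cos z.$$
For $z^2\geq2$ the squares of the two coefficients have sum at most $(9/5)^2$.
Together with $|\hat\rho|\leq1$, this gives $|\hat\rho(x)|\leq\min(1,0.12/x)$ for all
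$x>0$. Since $\coth x-1/x\leq\min(1,x/3)$, the last integral is at most
$$(0.12)^2\left(\tfrac16+\tfrac13\log25+\tfrac13\right)<0.0227.$$
Hence $E_0([-15,15])>0.002$.

\emph{The interval of length $23$.} For a real measure $\mu$ of compact support and
total mass $0$, Eq.~(\ref{gauss}) gives
$$\iint k_1(t-s)\,d\mu\,d\mu=-\int_0^\infty\frac{|\hat\mu(x)|^2}{\sinh x}\,dx\leq0.$$
So for any compactly supported probability measure $\mu_0$,
$$E_1(\Sigma)\leq2\max_\Sigma(k_1*\mu_0)-\int(k_1*\mu_0)\,d\mu_0.$$
Let $\mu_0$ be the arcsine measure on $[-R,R]$, where $R=12.4$. By Eq.~(\ref{gauss}),
$k_1$ is the convolution of $\log(|u|/2\pi)$ with the probability density
$\zeta(u)=\frac\pi4\cosh^{-2}\frac{\pi u}2$, whose Fourier transform is $x/\sinh x$.
Therefore
$$k_1*\mu_0=\log(R/4\pi)+g*\zeta,$$
where $g(t)=\operatorname{arcosh}(|t|/R)$ for $|t|\geq R$ and $g(t)=0$ otherwise.

We have $g(R+y)\leq\sqrt{2y/R}$ and $\zeta(u)\leq\pi e^{-\pi|u|}$. So for $|t|\leq23/2$,
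$$(g*\zeta)(t)\leq\frac{e^{-\pi(R-t)}+e^{-\pi(R+t)}}{\sqrt{2R}}<0.012.$$
For $0<y\leq3$ we have $g(R+y)\geq0.97\sqrt{2y/R}$, and the density of $\mu_0$ at $R-y$
is at least $1/(\pi\sqrt{2Ry})$. Counting both endpoints, we obtain
$$\int(g*\zeta)\,d\mu_0\geq\frac{0.97}R\int_0^3u\,\zeta(u)\,du\geq\frac{0.97\cdot0.22}{12.4}>0.017.$$
Here we used $\int_0^\infty u\,\zeta(u)\,du=(\log2)/\pi>0.2206$, and that the integral
over $u>3$ is less than $0.0003$. Since $\log(R/4\pi)<-0.013$, we conclude that
$$E_1([-23/2,23/2])<-0.013+0.024-0.017<0.$$
The corollary now follows from Theorem~\ref{main} with $q=1$. \qed

\end{document}
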